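\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\fk{\mathfrak}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\q{\mathfrak q}
\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\R{\mathbf R}
\def\eps{\varepsilon}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Val}{Val}

\begin{document}

\title{Zhou valuations on arithmetic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a regular excellent scheme of dimension at most three, not necessarily defined over a field. We show that three classes of nontrivial valuations on $X$ coincide up to scaling: Zhou valuations, valuations computing a finite asymptotic jumping number, and quasi-monomial valuations. In particular, the weak and strong Jonsson--Musta\c{t}\u{a} conjectures hold on threefolds of mixed characteristic, for every ideal $\q$, every residue characteristic and arbitrary residue fields.
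\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout this paper, $X$ is a separated, regular, connected, excellent Noetherian scheme with $1\le\dim X\le3$. No ground field is assumed. Our aim is to determine the Zhou valuations of such a scheme, for example of $\Spec\Z[x,y]$ or of a ramified regular local ring of dimension three.

\subsection{Background}
\subsubsection{Jumping numbers and the Jonsson--Musta\c{t}\u{a} conjecture}
For nonzero ideals $\q,\fk a$ and a nonzero graded sequence of ideals $\fk a_\bullet$, put
\[
\lct^\q(\fk a)=\inf_E\frac{A(\ord_E)+\ord_E(\q)}{\ord_E(\fk a)},\qquad
\lct^\q(\fk a_\bullet)=\sup_{\fk a_m\neq0}m\lct^\q(\fk a_m),
\]
where $E$ ranges over prime divisors over $X$ and $A$ is the log discrepancy. A valuation $v$ \emph{computes} $\lct^\q(\fk a_\bullet)<\infty$ if this number equals $(A(v)+v(\q))/v(\fk a_\bullet)$, where $v(\fk a_\bullet)=\inf_m v(\fk a_m)/m$.

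For schemes over $\Q$, Jonsson and Musta\c{t}\u{a} conjectured that some computing valuation is quasi-monomial (the weak version), and even that all of them are (the strong version) \cite[Conjecture 7.4]{JM12}. They settled dimension two, and Xu \cite{Xu20} proved the weak version for $\q=\mathcal O_X$. Canton \cite[Conjecture 7.17]{Can} formulated the conjecture in positive characteristic.

\subsubsection{Zhou valuations}
Let $\fk a^v_m$ be the ideal of functions of value at least $m$ under $v$. Following Bao--Guan--Zhou \cite{BGZ25}, a \emph{Zhou valuation related to $\q$} is a maximal element of the set of nontrivial valuations $v$ with $\lct^\q(\fk a^v_\bullet)\le1$.

Over $\Q$, \cite[Theorem 1.4]{BGZ25} shows that Zhou valuations compute all finite jumping numbers, and that they are quasi-monomial when $\q=\mathcal O_X$ or $\dim X\le2$. Bao--Guan--Mi--Sun--Yuan--Zhou \cite[Theorem 1.7]{BGMSYZ} have since proved the strong conjecture over $\Q$ in every dimension, and identified the multiples of Zhou valuations with the quasi-monomial valuations. Their proof uses strong openness and Skoda's $L^2$ division theorem, so it requires residue characteristic zero.

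\subsection{Main results}
Up to dimension three, we remove the hypothesis on the characteristic altogether.

\begin{theorem}\label{thmA}
Let $X$ be as above.
\begin{enumerate}
\item Every finite $\lct^\q(\fk a_\bullet)$ is computed by a Zhou valuation related to $\q$.
\item A Zhou valuation $v$ related to $\q$ satisfies $\lct^\q(\fk a_\bullet^v)=A(v)+v(\q)=1$.
\item For a nontrivial valuation $v$ on $X$, the following are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item a positive multiple of $v$ is a Zhou valuation related to some nonzero ideal;
\item $v$ computes some $\lct^\q(\fk a_\bullet)<\infty$;
\item $v$ is quasi-monomial.
\end{enumerate}
\end{enumerate}
In particular, both versions of the Jonsson--Musta\c{t}\u{a} conjecture hold on $X$.
\end{theorem}

The main point is (b)$\Rightarrow$(c). It follows from the next theorem, which lowers the log discrepancy of a valuation at an arbitrarily small relative cost.

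\begin{theorem}\label{thmB}
Let $v$ be a nontrivial valuation on $X$ with $A(v)<\infty$ that is not quasi-monomial. For every nonzero ideal $\q$ and every $\eps>0$, there are a valuation $w$ on $X$ and a number $\gamma>0$ such that
\[
w(\q)=v(\q),\qquad A(w)\le A(v)-\gamma,\qquad w\ge(1-\eps\gamma)v.
\]
\end{theorem}

The difficult case is that of rational rank one with a center of codimension three. In equal characteristic, we reduce the order of an ideal by the factor $4/5$, using a number of modifications that does not depend on the ideal. This uniformity is what allows us to treat graded sequences. Semistable models of binary forms take the place of hypersurfaces of maximal contact. We then transfer the result to mixed characteristic by tilting.

We do not prove Theorem \ref{thmA} in dimension four or more. The dimension enters through resolution of singularities and, more seriously, through the freeness of reflexive modules on regular surfaces in Proposition \ref{prop-flux}.

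Several ingredients have precedents. The compactness argument is modeled on \cite{JM12}, and the formal properties of Zhou valuations on \cite{BGZ25}. The implication (c)$\Rightarrow$(a) adapts \cite{JM14,BGZ25,BGMSYZ}. Counting values as in Section \ref{sec-defect} is familiar from Okounkov bodies \cite{LM09}, and a count in the value semigroup also appears in \cite{BGMSYZ}. The choice of semistable models is in the spirit of \cite{Kol97}, and the improvement at non-rational points recalls Hironaka's characteristic polygon \cite{CJS20}. Tilting and the approximation lemma are due to Scholze \cite{Sch12} and Kedlaya--Liu \cite{KL15}.

\subsection*{Organization}
Sections \ref{sec-prelim} and \ref{sec-charts} set up log discrepancies and local charts. Section \ref{sec-defect} treats transcendence defect one. Sections \ref{sec-uniform}--\ref{sec-order} treat the remaining case in equal characteristic, and Section \ref{sec-mixed} in mixed characteristic. The main theorems are proved in Section \ref{sec-proofs}.

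\subsection*{Notations and Conventions}
\begin{itemize}[leftmargin=1em]
\item $K$ is the function field of $X$. A \emph{model} is an integral scheme, proper and birational over $X$. All Noetherian rings are excellent.
\item $\Val_X$ is the set of real valuations of $K$ with a center on $X$, with the topology of pointwise convergence on $K^\times$. Valuations need not be trivial on the prime field.
\item $w\ge v$ means that $w(\fk b)\ge v(\fk b)$ for all nonzero ideals $\fk b$ on $X$.
\item A unit times a monomial is also called a monomial.
\end{itemize}

\section{Preliminaries}\label{sec-prelim}

The foundations in \cite{JM12} are written over $\Q$, so we check what we need.

\subsection{Log discrepancy}
A \emph{log-smooth pair} $(Y,D)$ is a regular model $Y$ with a reduced simple normal crossing divisor $D$ outside which $Y\to X$ is an isomorphism. By embedded resolution and principalization on regular excellent threefolds \cite{CJS20,CP19,CPS26}, any finite set of models is dominated by a log-smooth pair on which finitely many prescribed nonzero ideals and functions define divisors supported in $D$.

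Let $z_1,\dots,z_s$ be part of a regular system of parameters of a regular local ring $S$, and give them positive weights. The resulting filtration by monomial ideals has graded ring $(S/(z))[Z_1,\dots,Z_s]$, so it defines a valuation, called \emph{monomial}. A valuation is \emph{quasi-monomial} if it is monomial in the equations of components of $D$ for some log-smooth pair $(Y,D)$.

Given $v$ and $(Y,D)$, we can blow up strata until the components of $D$ through the center of $v$ have $\Q$-linearly independent values. This is a statement about subdivisions of cones (compare \cite[Lemma 3.6]{JM12}), and it does not change $v(K_{Y/X}+D)$.

For a divisorial valuation $w=c\ord_E$, with $E$ on a regular model $Y$, one has $A(w)=c(1+\ord_EK_{Y/X})$. We use the following standard facts \cite[Chapter 2]{Kol13}. For every log-smooth pair, $A(w)\ge w(K_{Y/X}+D)$, with equality if $w$ is monomial on the pair. A nontrivial valuation centered in codimension $n$ is divisorial if and only if its residual transcendence degree is $n-1$. In that case it is reached by finitely many blowups of its centers.

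For arbitrary $v\in\Val_X$, define
\[
A(v)=\sup_{(Y,D)}v(K_{Y/X}+D).
\]
This extends the divisorial definition. We write $A_S$ for this function on $\Spec S$.

\begin{lemma}\label{lem-basic}
The function $A$ is lower semicontinuous, and
\[Z_\q\coloneqq\{v\in\Val_X:A(v)+v(\q)\le1\}\]
is compact. Let $v$ be nontrivial, and let $(S,\m)$ be the local ring of its center on a regular model $Y$.
\begin{enumerate}
\item $v$ is the limit of a net of divisorial valuations $v_i$ centered at $\m$ with $A(v_i)\to A(v)$. Moreover $A(v)=A_S(v)+v(K_{Y/X})$.
\item \textup{(Izumi's inequality)} $v(f)\le\ord_\m(f)A_S(v)$ for $0\ne f\in\m$.
\item For a log-smooth pair $(Y,D)$, we have $A(v)=v(K_{Y/X}+D)$ if and only if $v$ is monomial on $(Y,D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The value of a divisor or an ideal depends continuously on the valuation, so $A$ is lower semicontinuous. Resolving $f\in K^\times$ gives a constant $C_f$ with $|v(f)|\le C_fA(v)$ for all $v$. Hence $Z_\q$ is closed in a product of compact intervals.

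(1) Take a log-smooth pair dominating $Y$ on which finitely many given functions, including generators of $\m$, are monomials. Approximate the values of $v$ on the boundary components by rational numbers, and take the corresponding monomial valuations. This produces a net with $\limsup A(v_i)\le A(v)$, and semicontinuity gives convergence. The last formula holds for divisorial valuations. It follows in general by applying the approximation on both $X$ and $\Spec S$.

(2) By (1) we may assume that $v$ is divisorial. If $\dim S=1$, equality holds. Otherwise blow up $\m$, and let $S'$ be the local ring of the new center, with $\m S'=(z)$. Then $f=z^df'$, where $d=\ord_\m f$ and $f'$ has order at most $d$. Also $A_S(v)\ge A_{S'}(v)+v(z)$. Conclude by induction on the number of blowups.

(3) For monomial $v$, approximate by rational weights and use semicontinuity. Conversely, assume equality. Blow up strata so that the components through the center have independent values. If the center were not the generic point of their intersection, an additional parameter $y$ would give $A(v)\ge v(K_{Y/X}+D)+v(y)$. So it is the generic point, and independence forces $v$ to be monomial on the new pair, hence on the original one.
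\end{proof}

\subsection{Jumping numbers and Zhou valuations}

\begin{lemma}\label{lem-Zhou}
We have $1/\lct^\q(\fk a_\bullet)=\max_{v\in Z_\q}v(\fk a_\bullet)$. The Zhou valuations related to $\q$ are the maximal elements of $Z_\q$, and every element of $Z_\q$ is dominated by one.
\end{lemma}

\begin{proof}
For a single ideal the formula follows from Lemma \ref{lem-basic}(1). The continuous functions $v\mapsto v(\fk a_m)/m$ form a downward directed family on the compact set $Z_\q$. Thus the infimum of their maxima is the maximum of their infimum.

The inclusions $\fk b^k\subseteq\fk a^v_{\lfloor kv(\fk b)\rfloor}$ show that $w(\fk a^v_\bullet)\ge1$ if and only if $w\ge v$. So $\lct^\q(\fk a^v_\bullet)\le1$ exactly when some element of $Z_\q$ dominates $v$. This identifies the maximal elements. By compactness, chains in $Z_\q$ have upper bounds, and Zorn's lemma applies.
\end{proof}

\section{Charts and their modifications}\label{sec-charts}

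\begin{definition}
A \emph{chart of type $(r,n)$}, with $1\le r\le n\le3$, consists of
\begin{itemize}[leftmargin=1em]
\item a regular local ring $(S,\m,\kappa)$ of dimension $n$;
\item a valuation $v$ centered at $\m$, with $A_S(v)<\infty$ and residue field algebraic over $\kappa$;
\item a part $u=(u_1,\dots,u_r)$ of a regular system of parameters, whose values form a basis of $\Gamma_v\otimes\Q$, where $\Gamma_v$ is the value group.
\end{itemize}
We put $\gamma(S)=A_S(v)-\sum_iv(u_i)$. When $r=1$ we write $\tau$ for $u_1$.
\end{definition}

If $(u,z)$ is part of a regular system of parameters, then $0<v(z)\le\gamma(S)$. Also, $v$ takes only finitely many values on $S$ below any given bound, because the rings $S/\m^k$ have finite length.

\begin{lemma}\label{lem-chart}
Let $v\in\Val_X$ be nontrivial with $A(v)<\infty$, and let $\eta>0$. There is a log-smooth pair, dominating any given model, whose local ring at the center of $v$ is a chart with $D=\{u_1\cdots u_r=0\}$ and $\gamma(S)<\eta$. We may require finitely many given nonzero ideals and functions to be principal monomials in $u$. If $r=n$, then $v$ is quasi-monomial.
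\end{lemma}

\begin{proof}
Add to the given functions some whose values span $\Gamma_v\otimes\Q$, and some whose residues form a transcendence basis of the residue extension. Finitely many suffice by Abhyankar's inequality. Resolve all the data on a pair with $v(K_{Y/X}+D)>A(v)-\eta$, and blow up strata to make the values independent. Functions of the second kind are now monomials of value zero, hence units. Finally $\gamma(S)=A(v)-v(K_{Y/X}+D)$.
\end{proof}

For a chart $S$ with $r=1$, we use three kinds of \emph{modifications} $S\to S'$.
\begin{itemize}[leftmargin=2.5em]
\item[(B)] \emph{Blowup.} Let $(\tau,z)$ be part of a regular system of parameters, and let $a\ge1$ be an integer with $av(\tau)\le v(z)$. Localize $S[z/\tau^a]$ at the center of $v$, and put $\tau'=\tau$.
\item[(C)] \emph{Completion.} Put $S'=\widehat S$ and $\tau'=\tau$.
\item[(R)] \emph{Generic root.} For an integer $M\ge1$, localize $S[\sigma,\zeta]/(\sigma^M\zeta-\tau)$ at $(\m,\sigma)$, and put $\tau'=\sigma$. Extend $v$ by the Gauss rule
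\[v\Bigl(\sum f_j\sigma^j\Bigr)=\min_j\bigl(v(f_j)+jv(\tau)/M\bigr),\qquad f_j\in\Frac S.\]
The new residue field is the purely transcendental extension $\kappa(\zeta)$.
\end{itemize}

\begin{lemma}\label{lem-mod}
Each modification gives a chart of the same type, with $\gamma(S')\le\gamma(S)$. Let $w'$ be divisorial and centered at $\m_{S'}$, with $w'(\tau')=v(\tau')$. Then its restriction $w$ to $S$ is divisorial and centered at $\m$, and
\[
w(\tau)=v(\tau),\qquad A_S(w)-A_S(v)\le A_{S'}(w')-A_{S'}(v).
\]
\end{lemma}

\begin{proof}
For (B), the relative canonical divisor is $a\operatorname{div}\tau$, and the assertions follow.

For (C), blowups of closed points commute with completion. So divisorial valuations centered at the closed points correspond, with equal log discrepancies. Take $v_i\to v$ as in Lemma \ref{lem-basic}(1). Let $0\ne f\in\widehat S$, and let $f_k\in S$ agree with $f$ modulo $\m^k$. Izumi's inequality bounds $v(f_k)$ and $v_i(f_k)$ uniformly for large $k$ and $i$. Hence these values stabilize in $k$, uniformly in $i$. Thus $v$ has an immediate extension to $\widehat S$, and $v_i\to v$ there. Semicontinuity gives $A_{\widehat S}(v)\le A_S(v)$.

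For (R), the extension of $v$ has rational rank one, so its residue field has transcendence degree one over $\kappa$. It is therefore algebraic over $\kappa(\zeta)$. Let $w'$ be any divisorial valuation centered at $\m_{S'}$. Its restriction $w$ is divisorial by a count of residual transcendence degrees. The ring $S'$ is birational over $S[\sigma]$, with relative canonical divisor $\operatorname{div}\tau$. Computing on the polynomial ring in $\sigma$ over the valuation ring of $w$ gives
\[
A_{S'}(w')+w(\tau)=A_{S[\sigma]}(w')\ge A_S(w)+w'(\sigma),
\]
with equality when $w'$ is given by the Gauss rule. The Gauss extensions of the $v_i$ converge to that of $v$, so $A_{S'}(v)+v(\tau)\le A_S(v)+v(\sigma)$. These two inequalities give the assertions.
\end{proof}

Let $S$ be a chart with $r<n$, and let $w_S$ be the monomial valuation in $u$ with weights $v(u_i)$. The initial form of $0\neq f\in S$ for $w_S$ is $\bar aU^\alpha$, with $0\ne\bar a\in S/(u)$. The \emph{residual order} $\nu(f)$ is the order of $\bar a$ in the regular local ring $S/(u)$. For $r=1$ and an ideal $I\not\subseteq\tau S$, let $\nu(I)$ be the order of the image of $I$ in $S/\tau$.

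\begin{lemma}\label{lem-Izumi}
For $0\ne f\in S$ we have $v(f)\le w_S(f)+\nu(f)\gamma(S)$.
\end{lemma}

\begin{proof}
If $r=1$, apply (R) with $M$ large. If $r=2$, blow up $(u_1,u_2)$ repeatedly along $v$; this runs the Euclidean algorithm on the two weights. In either case $w_S(f)$ and $\nu(f)$ are unchanged, $\gamma$ does not increase, and $\sum v(u_i)$ tends to zero. Eventually $f$ is a monomial times an element $f'$ of order at most $\nu(f)$. Izumi's inequality gives $v(f')\le\nu(f)(\gamma(S)+\sum v(u_i))$. Pass to the limit.
\end{proof}

\section{Valuations of transcendence defect one}\label{sec-defect}

\begin{proposition}\label{prop-defect}
Let $R$ be a chart of type $(r,r+1)$ on a model of $X$, and let $\eps>0$. There is a finite set $H\subset R\setminus\{0\}$ with the following property. If $S$ is a chart for $v$ on a higher model, in which the elements of $H$ are monomials, then the residual order on $S$ satisfies $\nu(g)\le\eps w_S(g)$ for all $0\ne g\in R$.
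\end{proposition}

\begin{proof}
Let $\kappa$ be the residue field of $R$. By Izumi's inequality, there is $c>0$ such that
\begin{equation}\label{eq-growth}
\dim_\kappa(\gr_vR)_{\le T}\ge cT^{r+1}\qquad(T\gg0).
\end{equation}
We claim that for every $L$ there is a finite set $H$ whose initial forms generate a $\kappa$-algebra $\mathcal A$ with $\dim\mathcal A_{\le T}\ge LT^r$ for $T\gg0$.

For $t_1,\dots,t_r\in R$ with independent values, let $e(t)\le\infty$ be the rank of $\gr_vR$ over the polynomial ring in their initial forms. A graded free submodule of rank $e$ has $(e+o(1))T^r/(r!\prod v(t_i))$ independent elements of degree at most $T$. So the claim holds unless $e(t)\le C\prod v(t_i)$ for some $C$ and all $t$.

Suppose this bound holds. Then the graded pieces of $\gr_vR$ have bounded dimension, and $\sum\Z v(t_i)$ has index at most $C\prod v(t_i)$ in $\Gamma_v$. In particular $\Gamma_v\cong\Z^r$. If $r=1$, there are $O(T)$ values in $[0,T]$. If $r=2$, fix $t_1$. Every value $\beta\le T$ taken on $R$ satisfies $|\det(v(t_1),\beta)|=O(T)$. This determinant and the real value of $\beta$ are independent linear forms on $\Z^2$, so there are $O(T^2)$ such $\beta$. Either case contradicts \eqref{eq-growth}, which proves the claim.

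Add generators of $\m_R$ to $H$, take $S$ as in the statement, and put $w=w_S$. Then $w(\m_R)=v(\m_R)$. The algebra $\mathcal A$ embeds in $\kappa_S[U]$, and products of elements of $H$ have $\nu=0$. Since $S/(u)$ is a discrete valuation ring, $(w,\nu)$ is a valuation of $K$ for the lexicographic order. Choose $f_0,f_1\in R$ with $\nu(f_1/f_0)=1$.

Let $g\in R$ have $k=\nu(g)\ge1$. Consider the elements
\[
f_1^jf_0^{k-j}g^ih,\qquad 0\le j<k,\quad 0\le i\le T/w(g),
\]
where $h$ runs through products of elements of $H$ that give a basis of $\mathcal A_{\le T}$. Different pairs $(i,j)$ give different values of $\nu$. So the initial forms of these elements for $(w,\nu)$ are linearly independent over $\kappa$. For large $T$ their $w$-values are at most $3T$. Hence
\[
\frac{k}{w(g)}LT^{r+1}\le\operatorname{length}\bigl(R/\m_R^{\lfloor3T/v(\m_R)\rfloor+1}\bigr)\le C'T^{r+1},
\]
where $C'$ depends only on $R$ and $v$. Take $L=C'/\eps$.
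\end{proof}

\section{Uniform families of charts}\label{sec-uniform}

Fix a complete chart $S^0=\kappa_0[[\tau,x,y]]$ of type $(1,3)$ containing a field, and put $\gamma_0=\gamma(S^0)$. We shall modify $S^0$ in ways that depend on an ideal. This section gives estimates that are independent of those choices.

Every chart $S$ obtained from $S^0$ by modifications contains a discrete valuation ring $O_S$ whose uniformizer is the distinguished parameter of $S$. Indeed, start with $\kappa_0[[\tau]]$, keep it under (B) and (C), and apply (R) to it along with $S$. Put $k_S=\Frac O_S$. We embed $\Frac S$ in a complete algebraically closed valued field $\Omega_S$, which under (R) we enlarge by the Gauss rule. For $f\neq0$, say that $f$ is \emph{$\delta$-close} to $\alpha$ if $v(f-\alpha)\ge v(f)+\delta$. For $\delta>0$ this is an equivalence relation, compatible with products and quotients.

\begin{definition}
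A family of such charts is \emph{uniform} if for every $T>0$ there are $D\ge1$ and $\delta\in(0,1]$ with the following property. For each member $S$ there is an extension $\ell\subseteq\Omega_S$ of $k_S$, of degree at most $D$, such that every $f\in S$ with $v(f)\le T$ is $\delta$-close to an element of $\ell$.
\end{definition}

Suppose that $v(f)\ge0$ and that $f$ is $\delta$-close to $\alpha\in\ell$. The conjugates of $\alpha$ over the completion of $k_S$ all have value $v(f)$. Approximating its minimal polynomial, we get a monic $P\in O_S[Z]$ of degree $d\in[1,D]$ with
\begin{equation}\label{eq-P}
v(P(f))\ge\delta,\qquad\text{and}\qquad P\equiv Z^d\pmod\tau\ \text{ if }v(f)>0.
\end{equation}
Take $T=\gamma_0$, and let $f$ be a parameter transversal to $\tau$. Then $P(f)\notin\tau S$ has residual order at most $D$. Lemma \ref{lem-Izumi} gives
\begin{equation}\label{eq-gain}
\gamma(S)\ge\delta/D\quad\text{for every member of the family.}
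\end{equation}

\begin{lemma}\label{lem-uniform}
For each $k$, the charts obtained from $S^0$ by at most $k$ modifications form a uniform family.
\end{lemma}

\begin{proof}
For $S^0$ itself, choose finitely many $e_i$ giving a homogeneous $\kappa_0$-basis of $(\gr_vS^0)_{\le T}$. The rational rank is one and the residue extension is algebraic. So there are $\alpha_i$ algebraic over $\kappa_0((\tau))$ with $v(e_i-\alpha_i)>v(e_i)$. Let $\ell$ be the field they generate. Since the values of $v$ on $S^0$ are discrete, a small $\delta$ works.

Now let $S$ range over a uniform family, and let $S\to S'$ be a modification. The case (C) follows by approximation. In the other two cases it suffices to treat elements $f$ of the ring before localization, since denominators have value zero. Let $v(f)\le T$.

For (R), write $f=\sum_jg_j\beta_j$, where $g_j\in S$ and $\beta_j\in O_{S'}$ is $\sigma^j$ times a power of $\tau$. Then $v(f)=\min v(g_j\beta_j)$. Discard the terms of value greater than $T+1$. In the remaining terms $v(g_j)\le T+1$, and we approximate each $g_j$ in $\ell$. So the constants of the given family for $T+1$ work, with the field $\ell(\sigma)$.

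For (B), let $D_1,\delta_1$ be the constants for the bound $\gamma_0$, and put $Z=z/\tau^a$. Since $v(z)\le\gamma_0$, formula \eqref{eq-P} gives a monic $P$ of degree at most $D_1$ with $v(P(Z))\ge\delta_1$. Fix $j$ with $j\delta_1\ge T+1$. Division by $P^j$ shows that $f\in S[Z]$ is $1$-close to a polynomial $f_1$ in $Z$ of degree less than $jD_1$. Then $\tau^{ajD_1}f_1$ lies in $S$ and has value at most $T+jD_1\gamma_0$. The constants of the given family for this last bound work.
\end{proof}

\section{Binary forms on a surface}\label{sec-forms}

Fix $\lambda\in\frac12\Z_{>0}$. For a field $k$, we view polynomials in $k[Y]$ of degree at most $2\lambda$ as elements of $\Sym^{2\lambda}V$, where $V=kY\oplus k\cdot1$. A finite set $G$ of such forms is \emph{semistable} if no nonzero $e\in V$ divides all of its members with multiplicity greater than $\lambda$. In other words, some member has degree at least $\lambda$, and every common root in $k$ has multiplicity at most $\lambda$.

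Suppose $k$ is complete for a discrete valuation $\ord$ with value group $\Z$. A \emph{norm} on $V$, written additively, is a function
\[\n(a_1e_1+a_2e_2)=\min_i(\ord a_i+p_i),\]
where $e_1,e_2$ is a basis, called \emph{orthogonal} for $\n$, and $p_i\in\R$. It induces norms on the symmetric and exterior powers. Put
\[
\mu(\n)=\min_{g\in G}\n(g)-\lambda\,\n(Y\wedge1),\qquad\rho(G)=\sup_\n\mu(\n).
\]
Let $\rho^\circ(G)$ be the supremum over norms with integral $p_i$, that is, over lattices. For a field that is not complete, we use its completion.

Adding the same number to $p_1$ and $p_2$ does not change $\mu$. Adding $t$ to one of them changes $\mu$ by at most $\lambda|t|$. Rounding to the nearest integer therefore gives
\begin{equation}\label{eq-round}
\rho(G)\le\rho^\circ(G)+\lambda/2.
\end{equation}

Now let $B$ be a two-dimensional regular local ring containing a field, with parameters $\tau,x$, residue field $\kappa$ and fraction field $F$. Let $G\subset B[y]$ be a finite set of polynomials of degree at most $2\lambda$, not all zero. For a valuation $o\colon F^\times\to\Z$ with $o(\tau)=1$, and for $h\in F$ and $c\in\R$, put
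\[
o_{h,c}\Bigl(\sum g_j(y-h)^j\Bigr)=\min_j\bigl(o(g_j)+jc\bigr),\qquad b=o_{h,c}(G)=\min_{g\in G}o_{h,c}(g).
\]
If $c\in\Z$, write the members of $\tau^{-b}G$ as polynomials in $Y=(y-h)/\tau^c$ and pass to the residue field of $o$. We call the result $\bar G$ the \emph{reduction} of $G$ at $(o,h,c)$.

\begin{proposition}\label{prop-flux}
Let $B'=B[Z]$, where $Z=x/\tau^a$ and $a\ge1$. Let $o$ and $o'$ be the $\tau$-adic valuations of $B$ and $B'$. Let $\bar G$ be any reduction at $o$, and let $\bar G'$ be a semistable reduction at $o'$. For every closed point $P$ of $\Spec B'/\tau=\mathbf A^1_\kappa$,
\[
0\le\deg(P)\,\rho^\circ_P(\bar G')\le\rho(\bar G).
\]
Here $\rho$ is taken for $\ord_x$, and $\rho_P^\circ$ for $\ord_P$.
\end{proposition}

\begin{proof}
Let $(h,c,b,Y)$ and $(h',c',b',Y')$ be the data of the two reductions, and set
\[
\vartheta=\bigl((b'-\lambda c')-(b-\lambda c)\bigr)/a.
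\]

\emph{Step 1. We have $\rho(\bar G)\ge\vartheta$, and $\bar G'$ has a norm $\n_\infty$ at $Z=\infty$ with $\mu(\n_\infty)\ge-\vartheta$.}

Put $s=1/Z$. The divisors of $o$ and $o'$ meet at a point with complete local ring $Q=\kappa[[\tau,x,s]]/(xs-\tau^a)$. Grade $\widetilde Q=\kappa[[\xi,\eta]]$ by $\Z/a$, with $\deg\xi=1$ and $\deg\eta=-1$. Then $Q$ is the part of degree zero, via $x=\xi^a$, $s=\eta^a$ and $\tau=\xi\eta$. The valuations $\ord_\eta$ and $\ord_\xi$ extend $o$ and $o'$.

The linear polynomials over $\widetilde Q[1/\tau]$ on which both $o_{h,c}$ and $o'_{h',c'}$ are nonnegative form a graded reflexive $\widetilde Q$-module of rank two. It is free, since $\widetilde Q$ is regular of dimension two, and it has a homogeneous basis by Nakayama's lemma. Multiplying the basis vectors by units of $\widetilde Q[1/\tau]$, we obtain a basis $e_1,e_2$ over $Q[1/\tau]$ that is orthogonal for both norms and satisfies $e_1\wedge e_2=y\wedge1$. Put $p_i=o_{h,c}(e_i)$ and $p_i'=o'_{h',c'}(e_i)$. Then $p_1+p_2=c$ and $p_1'+p_2'=c'$.

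Every nonzero $\varphi\in Q[1/\tau]$ lies in $\xi^{o'(\varphi)}\eta^{o(\varphi)}\widetilde Q$. Hence the residue of $\varphi/\tau^{o(\varphi)}$ in $\kappa((x))$ has order at least $(o'(\varphi)-o(\varphi))/a$.

Give the reduction of $e_i/\tau^{p_i}$ at $o$ the weight $(p_i'-p_i)/a$. For this norm, $Y\wedge1$ has value $(c'-c)/a$. Expand a member of $G$ in the monomials $e^\alpha$ of degree $2\lambda$. A term $\varphi e^\alpha$ survives in the reduction only if $o(\varphi)+\alpha\cdot p=b$, and then its value is at least
\[
\bigl(o'(\varphi)+\alpha\cdot p'-o(\varphi)-\alpha\cdot p\bigr)/a\ge(b'-b)/a.
\]
So this norm has $\mu\ge\vartheta$. Interchanging $(x,o)$ and $(s,o')$ produces $\n_\infty$.

\emph{Step 2. The product formula.}
The linear polynomials over $B'[1/\tau]$ with $o'_{h',c'}\ge0$ form a reflexive, hence projective, $B'$-module $\Lambda$. Checking in codimension one shows that $Y'\wedge1$ generates $\det\Lambda$ and that $\tau^{-b'}G\subset\Sym^{2\lambda}\Lambda$. Thus $\Lambda/\tau\Lambda$ gives a lattice with $\mu\ge0$ at every closed point of $\mathbf A^1_\kappa$. In particular $\rho_P^\circ(\bar G')\ge0$.

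Replace the lattice at $P$ by an arbitrary one. We obtain a free $\kappa[Z]$-module $\mathcal E$, with norms $\n_{P'}$ at all closed points $P'$ of $\mathbf A^1_\kappa$. Choose $0\neq f_1\in\mathcal E$ with $\n_\infty(f_1)$ maximal, and complete it to a basis with $\n_\infty(f_2)$ maximal. This basis is orthogonal for $\n_\infty$. Indeed, if $\n_\infty(f_2-tf_1)>\n_\infty(f_2)$ for some $t\in\kappa((1/Z))$, the polynomial part of $t$ would satisfy the same inequality.

By semistability, some member of $\bar G'$ has a nonzero coefficient $\varphi$ at a monomial $f_1^if_2^{2\lambda-i}$ with $i\le\lambda$. Write $Y'\wedge1=\Delta f_1\wedge f_2$. Then
\[
\mu(\n_{P'})\le\ord_{P'}\varphi-\lambda\ord_{P'}\Delta
\]
for every closed point $P'$ of $\mathbf P^1_\kappa$. At infinity this uses $\n_\infty(f_1)\ge\n_\infty(f_2)$ and $i\le\lambda$. Summing with the degrees as weights gives
\[\deg(P)\mu(\n_P)\le-\mu(\n_\infty)\le\vartheta\le\rho(\bar G).\qedhere\]
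\end{proof}

Generic roots let us use a rational number $c$ in a reduction. Let $k$ be the residue field of $o$. Form $G_0\subset k[Z]$ by replacing each $\sum g_j(y-h)^j\in G$ with $\sum\overline{g_j/\tau^{b-cj}}\,Z^j$, where the sum runs over the $j$ with $o(g_j)+cj=b$. After (R) with $Mc\in\Z$, the reduction in the variable $Y=(y-h)/\sigma^{Mc}$ is
\begin{equation}\label{eq-root}
\bar G=\zeta^bG_0(\zeta^{-c}Y).
\end{equation}
Its common roots are the $\zeta^c\alpha$, where $\alpha$ is a common root of $G_0$. For $\alpha$ algebraic over $k$,
\begin{equation}\label{eq-rational}
\zeta^c\alpha\in k(\zeta)\iff\alpha=0,\ \text{ or }\ c\in\Z\text{ and }\alpha\in k.
\end{equation}

\section{Reducing the residual order}\label{sec-order}

We keep the notation of Section \ref{sec-uniform}.

\begin{proposition}\label{prop-round}
For every $k$ there is $k'$ with the following property. Let $S$ be obtained from $S^0$ by at most $k$ modifications, and let $I\not\subseteq\tau S$ be an ideal. After at most $k'$ further modifications, there are a chart $S'$, an integer $b\ge0$ and an ideal $I'\not\subseteq\tau'S'$ such that
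\[
IS'\subseteq\tau'^{\,b}I',\qquad v(I)=v(\tau'^{\,b}I'),\qquad\nu(I')\le\tfrac45\nu(I).
\]
\end{proposition}

\begin{proof}
We may assume $N=\nu(I)\ge1$.

\emph{Step 0. Preparation.}
Apply (R) to make the residue field infinite, and then apply (C). By Cohen's theorem and a general choice of parameters, $S=B_0[[y]]$ with $B_0=\kappa[[\tau,x]]$, and the image of $I$ in $S/(\tau,x)$ is $(y^N)$.

Lemma \ref{lem-uniform} gives constants $D,\delta$ for the bound $\gamma_0$, depending only on $k$ and $S^0$. Take $P$ as in \eqref{eq-P} for $f=x$. By Lemma \ref{lem-Izumi}, $v(I)\le N\gamma_0$. So we may add $P(x)^{N\lceil\gamma_0/\delta\rceil}$ and a large power $\tau^L$ to $I$. This changes neither $v(I)$ nor the image of $I$ in $S/(\tau,x)$.

By Weierstrass preparation and division, the enlarged ideal is generated by a finite set $G\subset B_0[y]$ of polynomials of degree at most $N$. We can arrange that $G$ contains
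\begin{itemize}[leftmargin=1em]
\item a monic polynomial of degree $N$;
\item the element $\tau^L$;
\item an element congruent modulo $\tau$ to $x^{i_0}$, where $i_0\le CN$ and $C=D\lceil\gamma_0/\delta\rceil$.
\end{itemize}
Fix $l\ge1$ with $2^{-l}C\le1/20$. It does not depend on $I$.

From now on, each use of (R) is applied to all rings constructed so far, and $\sigma$ is renamed $\tau$. The operation (R) commutes with (B). By \eqref{eq-root}, it changes existing reductions only by constant rescalings and a purely transcendental extension of constants. So it preserves their semistability and orders, and the degrees of closed points.

\emph{Step 1. Blowing up the base.}
We construct two-dimensional regular local rings $B_0\subset\dots\subset B_l$. The same blowups give charts $S=S_0\subset\dots\subset S_l$, with $\widehat S_j=\widehat B_j[[y]]$.

Given $B_j$, with residue field $\kappa_j$, choose parameters $(\tau,x_j)$ with $v(x_j)$ maximal. This is possible because $v(x_j)\le\gamma_0$. Put $a_0=v(x_j)/v(\tau)\in\Q$. By maximality, either $a_0\notin\Z$, or the residue of $x_j/\tau^{a_0}$ is not in $\kappa_j$.

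Apply (R) so that $a=v(x_j)/v(\tau)$ becomes an integer. Let $B_{j+1}$ be the localization of $B_j[x_j/\tau^a]$ at the center of $v$. The residue of $x_j/\tau^a$ is $\zeta^{a_0}\alpha$, with $\alpha\ne0$ algebraic over the former residue field. By \eqref{eq-rational}, the center is a point of \emph{degree at least two} on the exceptional line.

\emph{Step 2. Blowing up the fiber.}
Let $o$ be the $\tau$-adic valuation of $B_l$. Maximize
\begin{equation}\label{eq-max}
o_{h,c}(G)-Nc/2\qquad\text{over }h\in\m_{B_l},\quad0\le c\le v(y-h)/v(\tau).
\end{equation}
For fixed $h$, this function is concave and piecewise linear in $c$, with breaks in $\frac1{N!}\Z$. The endpoint $v(y-h)/v(\tau)$ takes finitely many values, all rational. Also $o_{h,c}(G)\le Nc$. So the maximum is attained at a rational $c$.

Use (R) to make $c$ an integer. Let $S'$ be the localization of $S_l[Y]$, where $Y=(y-h)/\tau^c$, at the center of $v$. Put $b=o_{h,c}(G)$ and $I'=\tau^{-b}GS'$. Then $\nu(I')$ is the order at the center of the reduction $\bar G_l\subset(B_l/\tau)[Y]$.

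Maximality has two consequences.
\begin{enumerate}[label=(\roman*)]
\item Some member of $\bar G_l$ has degree at least $N/2$. For $c>0$ this is the condition on the left derivative in \eqref{eq-max}. For $c=0$, use the monic member.
\item If a primitive linear polynomial over $B_l/\tau$ divides $\bar G_l$ with multiplicity greater than $N/2$, then it is a unit at the center.
\end{enumerate}
To prove (ii), suppose the factor vanishes at the center. It is then $Y-\beta$ with $\beta\in B_l/\tau$, up to a unit. Return to the notation before the last (R). By \eqref{eq-rational}, $\beta=\zeta^c\alpha$, where either $\alpha=0$, or $c\in\Z$ and $\alpha\in B_l/\tau$. In the second case, add $\tau^c$ times a lift of $\alpha$ to $h$; this does not change $o_{h,c}$. In both cases we now have $v(y-h)>cv(\tau)$, so $h\in\m_{B_l}$ and $c$ may be increased. The right derivative in \eqref{eq-max} is positive, a contradiction.

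Let $s\ge0$ be the largest multiplicity of a common root of $\bar G_l$ in $\Frac(B_l/\tau)$, and put $\lambda=\max\{N/2,s\}$. Then $N/2\le\lambda\le N$. By (i), $\bar G_l$ is semistable as a set of forms of degree $2\lambda$.

\emph{Step 3. Semistable reductions along the tower.}
For $0<j<l$, let $o$ be the $\tau$-adic valuation of $B_j$, and maximize $o_{h,c}(G)-\lambda c$ over all $h\in\Frac B_j$ and $c\in\R$. This function is at most $\min\{Nc,L\}-\lambda c\le L$. For fixed $h$ it has a maximum at a break, with value in $\frac1{2\cdot N!}\Z$. So a global maximum exists with $c$ rational.

The one-sided derivatives show that $G_0$ has a member of degree at least $\lambda$, and that zero is a common root of multiplicity at most $\lambda$. If $c\in\Z$, translating $h$ gives the same bound for every root in the residue field of $o$. By \eqref{eq-rational}, one application of (R) yields a semistable reduction $\bar G_j$.

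For $j=0$, let $\bar G_0$ be the reduction with $h=c=0$. Every norm has an orthogonal basis of the form $Y-\beta,\,1$, and we may normalize its weights to be $t,0$. Then $\mu\le\min\{Nt,i_0\}-\lambda t\le i_0$. So $\rho(\bar G_0)\le CN$.

Let $\rho_j^\circ=\rho^\circ(\bar G_j)$, taken for the valuation of $B_j/\tau$. Step 1, Proposition \ref{prop-flux} and \eqref{eq-round} give $2\rho^\circ_{j+1}\le\rho_j^\circ+\lambda/2$. Therefore
\begin{equation}\label{eq-final}
\rho_l^\circ\le\lambda/2+2^{-l}CN\le\lambda/2+N/20.
\end{equation}

\emph{Step 4. The order at the center.}
Let $\pi$ be a uniformizer of $B_l/\tau$, and let $\pi^i$ be its largest power dividing $\bar G_l$. The standard lattice shows that $i\le\rho_l^\circ$. Choose a member $\pi^ig$ of $\bar G_l$ with $g$ primitive. There are three cases.

If $s>N/2$, then by (ii), $g$ is a unit at the center times a primitive polynomial of degree at most $N-s$. By \eqref{eq-final},
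\[\nu(I')\le i+N-s\le N-s/2+N/20\le4N/5.\]

If $s\le N/2$ and the center is not a rational point of the line $\pi=0$, then $g$ vanishes there to order at most $N/2$. So $\nu(I')\le\rho_l^\circ+N/2\le4N/5$.

If $s\le N/2$ and the center is a rational point $(\pi,Y-\beta)$, give $Y-\beta$ and $1$ the weights $1$ and $0$. This lattice has $\mu=\nu(I')-N/2$. Again $\nu(I')\le\rho_l^\circ+N/2\le4N/5$.

We have used at most $3l+3$ modifications.
\end{proof}

For a chart $S$ of type $(1,3)$, consider the following statement.
\begin{itemize}[leftmargin=2.5em]
\item[$(*)$] For every $\eps>0$ there is $\gamma_1>0$ with this property. For every $T\ge1$ there are $\gamma\ge\gamma_1$ and a divisorial valuation $w$ centered at $\m$ such that
\[w(\tau)=v(\tau),\qquad A_S(w)\le A_S(v)-\gamma,\]
and $w(f)\ge(1-\eps\gamma)T$ for all $f\in S$ with $v(f)\ge T$.
\end{itemize}
By Lemma \ref{lem-mod}, $(*)$ holds for $S$ if it holds for a modification of $S$.

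\begin{theorem}\label{thm-equal}
Statement $(*)$ holds for every chart of type $(1,3)$ containing a field.
\end{theorem}

\begin{proof}
We may assume that the chart is complete, and take it as $S^0$. The ideal $I=\{f:v(f)\ge T\}$ contains $\m^{\lceil T/v(\m)\rceil}$. So $\nu(I)\le C_0T$, with $C_0$ independent of $T$.

Apply Proposition \ref{prop-round} $j$ times, where $(4/5)^jC_0\le\eps/2$. We obtain $S',b,I'$ as in that proposition, with $\nu(I')\le\eps T/2$. The total number of modifications is bounded independently of $T$. By \eqref{eq-gain}, $\gamma\coloneqq\gamma(S')/2$ is at least a positive constant $\gamma_1$.

Let $w'$ be monomial on $S'$, with weight $v(\tau')$ on $\tau'$ and weight $\eta$ on the other two parameters. Here $\eta\le\gamma/2$ is a positive rational multiple of $v(\tau')$. Then $w'$ is divisorial, and $A_{S'}(w')-A_{S'}(v)=2\eta-2\gamma\le-\gamma$. By Lemma \ref{lem-mod}, its restriction $w$ has the first two required properties. By Lemma \ref{lem-Izumi},
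\[
w(I)\ge bv(\tau')=v(I)-v(I')\ge T-2\gamma\nu(I')\ge(1-\eps\gamma)T.\qedhere
\]
\end{proof}

\section{Mixed characteristic}\label{sec-mixed}

Step 0 above uses a presentation $S=B_0[[y]]$, which a ramified regular local ring need not have. We therefore pass to a tilt. The first lemma shows that this preserves small log discrepancies.

\begin{lemma}\label{lem-close}
Let $S\to V$ and $S^\flat\to V^\flat$ be local homomorphisms from regular local rings to real valuation rings, and let $u,u^\flat$ be the induced semivaluations. Let $\theta\in\m_S$ and $\theta^\flat\in\m_{S^\flat}$ satisfy $u(\theta)=u^\flat(\theta^\flat)<\infty$. Suppose there are compatible isomorphisms
\[S/\theta\cong S^\flat/\theta^\flat,\qquad V/\theta\cong V^\flat/\theta^\flat,\]
the second of which preserves the values of nonzero elements. If $u$ is a divisorial valuation with $A_S(u)<u(\theta)$, then $u^\flat$ is a divisorial valuation and $A_{S^\flat}(u^\flat)=A_S(u)$.
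\end{lemma}

\begin{proof}
The two regular rings have the same dimension $n$. Izumi's inequality gives $\theta\in\m_S^2$. Comparing embedding dimensions gives $\theta^\flat\in\m_{S^\flat}^2$. Thus regular parameters $z_1,\dots,z_n$ of $S$ correspond to regular parameters $z_i^\flat$ of $S^\flat$. Their values agree, because $u(z_i)\le A_S(u)<u(\theta)$. This proves the case $n=1$.

Let $n>1$, and suppose $z=z_1$ has the least value. The presentation
\[S[\m/z]=S[T_2,\dots,T_n]/(zT_i-z_i)\]
gives an isomorphism $S[\m/z]/\theta\cong S^\flat[\m_{S^\flat}/z^\flat]/\theta^\flat$. In the first ring, and also in $V/\theta$, the annihilator of $z$ is generated by $\theta'=\theta/z$. The same holds on the other side. We therefore get isomorphisms modulo $\theta'$ and $\theta^\flat/z^\flat$. They are compatible, because the two images of each $T_i$ in $V/\theta$ agree after multiplication by $z$.

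Localize at the centers, and call the first local ring $S'$. Then
\[
A_{S'}(u)=A_S(u)-(n-1)u(z)<u(\theta'),
\]
so the hypotheses persist. The correction $(n-1)u(z)$ is the same on both sides. Conclude by induction on the number of blowups needed to reach $u$.
\end{proof}

\begin{theorem}\label{thm-mixed}
Let $S$ be a chart of type $(1,3)$ and of mixed characteristic $(0,p)$. If $p$ is a unit times a power of $\tau$ and $\gamma(S)<v(p)$, then $(*)$ holds for $S$.
\end{theorem}

\begin{proof}
After (R) with $M$ large and (C), we may assume that $S$ is complete and $A_S(v)<v(p)$.

\emph{Step 1. A perfectoid cover.}
Let $C$ be a Cohen ring of $\kappa$, and put $\fk S=C[[\tau,x,y]]$. Then $S=\fk S/(p-U\tau^e)$ for a unit $U$. Put $S^\flat=\kappa[[\tau,x,y]]$, so that $S/p=S^\flat/\tau^e$. Let $R^\flat$ be the $\tau$-adic completion of the perfect closure of $S^\flat$.

Lift a $p$-basis of $\kappa$ to $C$. Let $\phi$ be the Frobenius lift on $\fk S$ that raises these lifts and $\tau,x,y$ to the $p$-th power. It gives a map $\fk S\to W(R^\flat)$ sending $\tau,x,y$ to their Teichm\"uller representatives. The image of $p-U\tau^e$ is primitive of degree one. Hence
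\[R=W(R^\flat)/(p-U[\tau]^e)\]
is a $p$-torsion free perfectoid ring with tilt $R^\flat$.

Let $\mathcal M$ be the compact space of semivaluations $u\colon R\to[0,\infty]$ with $u(p)=v(p)$. We use two facts; see \cite[Sections 3.3--3.6]{KL15}, and also \cite[Lemma 2.3.1]{CS24} for the second.
\begin{itemize}[leftmargin=2.5em]
\item[(T1)] The rule $u^\flat(f)=u([f])$ is a homeomorphism from $\mathcal M$ onto the space of nonnegative semivaluations of $R^\flat$ with value $v(\tau)$ at $\tau$. The completed residue field of $u^\flat$ is the tilt of that of $u$. In particular, the two fields have the same value group and residue field. Their valuation rings satisfy $V/p\cong V^\flat/\tau^e$, compatibly with values and with $R/p=R^\flat/\tau^e$.
\item[(T2)] For $g\in R$ and $T>0$, there is $g^\flat\in R^\flat$ such that
\[\min\{u(g),T\}=\min\{u^\flat(g^\flat),T\}\quad\text{for all }u\in\mathcal M.\]
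\end{itemize}

Every valuation centered at $\m_S$ with value $v(p)$ at $p$ extends to an element of $\mathcal M$. Indeed, $S/p\to R/p$ is faithfully flat, since Frobenius is flat on $S^\flat$. So the $p$-completed tensor product of $R$ with the valuation ring is nonzero and $p$-torsion free. After inverting $p$ it has a nonempty Berkovich spectrum.

The completed residue field of such an extension is the completion of an algebraic extension of $\Frac S$. To see this, note that the colimit of $\fk S$ along $\phi$ has $p$-adically dense image in $R$. In the $j$-th copy of $\fk S$, consider the subring generated over $\phi^j(\fk S)$ by $\tau,x,y$ and the lifted $p$-basis. It is integral over $\phi^j(\fk S)$. It is dense for the topology of the maximal ideal, and hence for the valuation.

\emph{Step 2. Tilting $v$.}
Take divisorial $v_i\to v$ centered at $\m_S$ with $A_S(v_i)\to A_S(v)$, scaled so that $v_i(p)=v(p)$. Extend them to $u_i\in\mathcal M$, and pass to a subnet converging to some $u$. Then $u$ extends $v$. Let $v_i^\flat$ and $v^\flat$ be the restrictions of $u_i^\flat$ and $u^\flat$ to $S^\flat$.

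By (T1) and Lemma \ref{lem-close}, eventually $v_i^\flat$ is divisorial with $A_{S^\flat}(v_i^\flat)=A_S(v_i)$. Izumi's inequality then shows that $v^\flat$ is finite on nonzero elements. Semicontinuity gives
\[A_{S^\flat}(v^\flat)\le A_S(v).\]
The values of $v^\flat$ on $\tau,x,y$ are those of $v$. By Step 1 and (T1), $v^\flat$ has rational rank one and its residue field is algebraic over $\kappa$. Thus $(S^\flat,\tau,v^\flat)$ is a chart of type $(1,3)$. Given $\eps$, let $\gamma_1$ be the constant that Theorem \ref{thm-equal} provides for it.

\emph{Step 3. Untilting the new valuation.}
Fix $T\ge1$, and let $g_1,\dots,g_k$ generate $\{f\in S:v(f)\ge T\}$. Choose $g_j^\flat$ as in (T2). After changing them by multiples of a high power of $\tau$, we may assume that $h_j=(g_j^\flat)^{p^m}\in S^\flat$ for some $m$ and all $j$. Then $v^\flat(h_j)\ge p^mT$.

Apply $(*)$ on $S^\flat$ with the bound $p^mT$. We get $\gamma\ge\gamma_1$ and a divisorial $w^\flat$ with
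\[
w^\flat(\tau)=v(\tau),\qquad A_{S^\flat}(w^\flat)\le A_S(v)-\gamma<v(p),\qquad w^\flat(h_j)\ge(1-\eps\gamma)p^mT.
\]
Extend $w^\flat$ to $R^\flat$, untilt it by (T1), and let $w$ be the restriction to $S$. Lemma \ref{lem-close}, with the two sides exchanged, shows that $w$ is divisorial and $A_S(w)=A_{S^\flat}(w^\flat)$. It is centered at $\m_S$, and $w(\tau)=v(\tau)$. Finally, (T2) gives $w(g_j)\ge(1-\eps\gamma)T$ for all $j$.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{lem-chart}, choose a chart in which $\q$ is a principal monomial ideal. Since $v$ is not quasi-monomial, its type is $(1,2)$, $(2,3)$ or $(1,3)$.

In the first two cases, call the chart $R$, and choose a higher chart $S$ as in Proposition \ref{prop-defect}, again by Lemma \ref{lem-chart}. Put $w=w_S$ and $\gamma=\gamma(S)>0$. Then $w(\q)=v(\q)$ and $A(w)=A(v)-\gamma$. Lemma \ref{lem-Izumi} gives $v(g)\le(1+\eps\gamma)w(g)$ for $g\in R$. So $w\ge(1-\eps\gamma)v$.

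In the third case, call the chart $S$. If $S$ contains no field, it has mixed characteristic $(0,p)$. By Lemma \ref{lem-chart} we may then assume that $p$ is a monomial and $\gamma(S)<v(p)$. So $(*)$ holds, by Theorem \ref{thm-equal} or Theorem \ref{thm-mixed}.

Let $w_T$ and $\gamma_T$ be given by $(*)$. Since $\q$ and $K_{Y/X}$ are monomial in $\tau$, we have $w_T(\q)=v(\q)$ and $A(w_T)\le A(v)-\gamma_T$. By compactness, a subnet of $(w_T,\gamma_T)$ converges as $T\to\infty$ to some $(w,\gamma)$ with $\gamma>0$. Then $w(\q)=v(\q)$ and $A(w)\le A(v)-\gamma$. For $0\neq f\in\m_S$, applying $(*)$ to a power of $f$ gives
\[
w_T(f)\ge(1-\eps\gamma_T)\frac{T}{\lceil T/v(f)\rceil}.
\]
In the limit, $w(f)\ge(1-\eps\gamma)v(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Lemma \ref{lem-Zhou}, a Zhou valuation $v$ is maximal in $Z_\q$. Scaling gives $A(v)+v(\q)=1$. If $w\in Z_\q$ and $w(\fk a^v_\bullet)\ge1$, then $w=v$. As $v(\fk a^v_\bullet)=1$, we get $\lct^\q(\fk a^v_\bullet)=1$. This proves (2) and (a)$\Rightarrow$(b).

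For (1), take a maximizer of $w(\fk a_\bullet)$ on $Z_\q$. A Zhou valuation dominating it is also a maximizer, so it computes the jumping number.

(b)$\Rightarrow$(c). Normalize $v$ by $A(v)+v(\q)=1$. If $v$ is not quasi-monomial, apply Theorem \ref{thmB} with $\eps=1/2$. Then $0<\gamma\le1$, and
\[
\frac{A(w)+w(\q)}{w(\fk a_\bullet)}\le\frac{1-\gamma}{(1-\gamma/2)\,v(\fk a_\bullet)}<\lct^\q(\fk a_\bullet).
\]
This contradicts Lemma \ref{lem-Zhou}.

(c)$\Rightarrow$(a). Let $v$ be monomial on $(Y,D)$, with positive weights on $D_1,\dots,D_r$. Choose an affine neighborhood $U$ of its center on $X$, and an affine neighborhood $V$ of its center on $Y$ lying over $U$. Shrink $V$ so that it meets no other component of $D$, the $D_i$ are principal on it, and their intersection in $V$ is irreducible. Write
\[\mathcal O(V)=\mathcal O(U)[a_1/b,\dots,a_s/b]\]
with nonzero $a_j,b\in\mathcal O(U)$, where $a_i/b$ defines $D_i$ for $i\le r$. Extend $(a_j)$ and $(b)$ to ideals $\fk b_j$ and $\fk b$ on $X$, and put $\fk c=\fk b\cdot\mathcal I_{X\setminus U}$. On the set
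\[
\Pi=\{w\in\Val_X:w(\fk b)\ge v(\fk b),\ w(\fk b_j)\ge v(\fk b_j)\text{ for all }j\},
\]
the function $d(w)=w(\fk c)-v(\fk c)$ is nonnegative.

If $w\in\Pi$ and $d(w)=0$, then $w$ is centered in $U$ and $w(b)=v(b)$. So $w$ is centered in $V$, and $w(D_i)\ge v(D_i)$ for $i\le r$. By Lemma \ref{lem-basic}(3),
\begin{equation}\label{eq-face}
A(w)\ge A(v),\quad\text{with equality only for }w=v.
\end{equation}

Take a log-smooth pair $(Y',D')$ resolving $\fk c$, $\fk b$ and the $\fk b_j$. The valuations in $\Pi$ that are monomial on this pair form finitely many polyhedra, each contained in an orthant. On them, $A$ and $d$ are affine with nonnegative linear coefficients. By \eqref{eq-face}, there is an integer $N\ge0$ such that $A+Nd\ge A(v)$ at every vertex, and hence on every polyhedron.

Any $w\in\Pi$ can be replaced by the monomial valuation with the same values on the components of $D'$. This keeps $w$ in $\Pi$, preserves $d$, and does not increase $A$. So $A+Nd\ge A(v)$ on all of $\Pi$.

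Put $\q=\fk c^{N+1}$. If $w\ge v$ and $A(w)+w(\q)\le A(v)+v(\q)$, then $w\in\Pi$ and $d(w)=0$. So $w=v$ by \eqref{eq-face}. Thus $v/(A(v)+v(\q))$ is maximal in $Z_\q$, and it is a Zhou valuation related to $\q$.
\end{proof}

\end{document}
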